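\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calK}{\mathcal K}
\newcommand{\bM}{\mathbf M}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\Var}{\mathrm{Var}}

\title{Level lines of Lipschitz functions on the triangular lattice converge to $\CLE_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

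\begin{abstract}
A uniform integer-valued Lipschitz function on a domain of size $N$ of the triangular lattice is shown to have variance $(\pi^{-2}+o(1))\log N$ at the origin.

Its level lines, which form the loop $O(2)$ model, converge to nested $\CLE_4$. Under Dobrushin boundary conditions the interface converges to $\SLE_4$, which answers a question of Schramm. These results hold, with the same constant, for every edge-weight $x\in[1/\sqrt2,1]$.

We start from the recent theorem that, in smooth domains, the function converges to an unidentified multiple of the Gaussian free field. The main steps are an RSW estimate valid up to arbitrary boundaries and an extension of the free-field limit to rough domains.
\end{abstract}

\tableofcontents

\section{Introduction}

Delocalised planar height functions are expected to converge to a multiple of the Gaussian free field (GFF). The multiple usually varies with the parameters of the model. For Lipschitz functions on the triangular lattice it is predicted not to: a unit step of the function should equal the height gap of the GFF throughout the delocalised phase. The level lines should then converge to those of the field.

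We prove this prediction for all edge-weights for which delocalisation is known, including the uniform model. The difficulty is that exploring a level line leaves a domain with a fractal boundary. Most of the paper is therefore spent on estimates that assume nothing about the boundary.

Throughout, $x\in[1/\sqrt2,1]$ is fixed.

\subsection{Lipschitz functions}

Let $\bbH$ be the hexagonal lattice, placed so that the centres of its faces form the triangular lattice $\bbT\ni0$ with edges of length one. The faces are called \emph{sites}. A \emph{domain} $\calD$ is a bounded simply connected open set whose boundary is a union of edges of $\bbH$; slits are allowed. Two sites of $\calD$ are adjacent if the interior of their common edge lies in $\calD$. A site with an edge on $\partial\calD$ is a \emph{boundary site}.

A boundary condition $\xi$ assigns an element of $\half\bbZ$ to each boundary site. Consider the integer-valued functions $h$ that differ by at most $1$ between adjacent sites and satisfy $|h-\xi|\le\half$ on the boundary. The measure $\mu_\calD^\xi$ gives $h$ a weight
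\[
x^{\#\{u\sim v\,:\,h(u)\ne h(v)\}}.
\]
A half-integer value of $\xi$ leaves two choices and is called \emph{free}. \emph{Dobrushin} boundary conditions equal $1$ on one boundary arc and $0$ on the complementary arc.

\begin{thm}\label{thm:var}
Consider zero boundary conditions. The following hold uniformly in $\calD$.
\begin{itemize}
\item[(i)] As $n=\mathrm{dist}(0,\calD^c)\to\infty$,
\[
\Var(h(0))=\big(\pi^{-2}+o(1)\big)\log n,
\]
and $\pi h(0)/\sqrt{\log n}$ converges in law to a standard normal variable.
\item[(ii)] As $|u-v|\to\infty$, if $\calD$ contains the ball of radius $2|u-v|$ around $u$,
\[
\Var(h(u)-h(v))=\big(2\pi^{-2}+o(1)\big)\log|u-v|.
\]
\end{itemize}
\end{thm}

Let $G_D(z,w)\sim-\log|z-w|$ be the Dirichlet Green function of $D$, and let $\Gamma_D$ be the GFF with covariance $G_D$. View $h$ as constant on each face and write $h(\varphi)=\int h\varphi$.

\begin{thm}\label{thm:gff}
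Let $\calD_\delta$ be uniformly bounded domains of $\delta\bbH$. Assume that conformal maps $f_\delta:\bbD\to\calD_\delta$ converge locally uniformly to a conformal map $f:\bbD\to D$. Take either zero boundary conditions, with $u=0$, or Dobrushin boundary conditions. In the latter case, assume that the preimage of the arc with value $1$ converges, and let $u$ be the harmonic measure of the limiting arc.

Then, for every bounded $\varphi$ with compact support in $D$, $\bbE h(\varphi)\to u(\varphi)$ and
\[
h(\varphi)\longrightarrow u(\varphi)+\tfrac1\pi\Gamma_D(\varphi)\qquad\text{in law}.
\]
\end{thm}

Variance of order $\log n$ was proved in \cite{DGPS} for $x=1/\sqrt2$, by Glazman and Manolescu \cite{GM} for $x=1$, and by Glazman and Lammers \cite{GL} for the whole interval. The strongest previous results are two preprints of OpenAI. The first \cite{O1} proves convergence to a multiple of the GFF in $C^2$ domains with zero boundary conditions. It neither identifies the multiple nor shows that it is independent of $x$. The second \cite{O2} treats Dobrushin boundary conditions in smooth domains for $x=1$, and expresses the multiple as a series. In the notation of \cite{O1}, Theorem~\ref{thm:gff} gives $\sigma(x)=\sqrt{2/\pi}$.

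\subsection{The loop $O(2)$ model}

The \emph{level lines} of $h$ are formed by the edges of $\bbH$ that separate different heights. Under zero boundary conditions they are disjoint loops, with weight $2^{\#\text{loops}}x^{\#\text{edges}}$. This is the loop $O(2)$ model. Under Dobrushin boundary conditions there is also an \emph{interface} between the two marked points.

\begin{thm}\label{thm:curves}
Let $D$ be a Jordan domain. Let $\calD_\delta$ be domains of $\delta\bbH$ bounded by simple polygons that converge uniformly, as parametrised curves, to $\partial D$.
\begin{itemize}
\item[(i)] Under Dobrushin boundary conditions with marked points converging to $a\ne b$, the interface converges in law to chordal $\SLE_4$ from $a$ to $b$ in $D$.
\item[(ii)] Under zero boundary conditions, the collection of all loops converges in law to nested $\CLE_4$ in $D$.
\end{itemize}
\end{thm}

Curves are compared in the uniform distance up to reparametrisation. Two collections of loops are $\eps$-close if there is a partial matching between them that covers all loops of diameter greater than $\eps$ and pairs loops at distance at most $\eps$.

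For $x=1$, point (i) settles the interface part of \cite[Problem 2.2]{Sch}, left open in \cite{O2}. Point (ii) is the case $n=2$, $x\le1$ of the conjectured conformal invariance of the loop $O(n)$ model \cite{Nie,KN}. Related results concern the discrete GFF \cite{SS09} and, recently, the six-vertex model and the random-cluster model with $q=4$ on $\bbZ^2$ \cite{A1,A2}.

The conjecture covers all $x\ge1/\sqrt2$. We do not treat $x>1$, where the FKG inequalities used below fail. Nor do we prove localisation for $x<1/\sqrt2$.

\subsection{Inputs and sources of the method}

We use two earlier results on the model.

\begin{thm}[\cite{GM,GL}]\label{thm:A}
There exist $c>0$, $\rho>1$ and $r_0$ with the following property. Under zero boundary conditions on any domain containing $B(z,\rho r)$, where $r\ge r_0$, with probability at least $c$ some loop in $B(z,\rho r)$ surrounds $B(z,r)$.
\end{thm}

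For $x=1$ this is \cite[Thm.~1.2(iv)]{GM}. In general it follows, as in \cite[Sec.~5.2]{GM}, from the circuit estimate (55) in the third arXiv version of \cite{GL}. The revised version of \cite{O1} also supplies a proof of that estimate.

\begin{thm}[\cite{O1}]\label{thm:B}
There exists $\beta=\beta(x)>0$ with the following property. If $D$ is a disc and $\calD_\delta\subset D$ are as in Theorem~\ref{thm:curves}, then under zero boundary conditions $h$ converges in law, as a distribution, to $\beta\Gamma_D$.
\end{thm}

Theorem~\ref{thm:B} comes from a preprint, and our results depend on it. It is used once, in Step 3 of Section~\ref{sec:markov}.

Section~\ref{sec:spin} is a version of the spin formalism of \cite{GM,GL}, with comparisons of separated boundary data as in \cite{O1,O2}. Analytic continuation of translations was used for height functions in \cite{DKLM}. The strategy of opening gaps in the boundary and moving its pieces in three directions is due to \cite{O1,O2}. Those papers also attach paths to the boundary through a comparison of means. The new ingredients here are a crossing estimate uniform over all quads (Theorem~\ref{thm:rsw}) and a grafting construction that needs only three gaps, however rough the boundary. The identification of $\SLE_4$ follows \cite{SS05}. The identification of lattice loops through local sets is in the spirit of \cite{DLQ}.

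\paragraph{Structure of the paper}
Section~\ref{sec:spin} sets up the spin representation and Section~\ref{sec:rsw} proves the crossing estimate. Section~\ref{sec:gff} proves Theorem~\ref{thm:gff} with $\beta$ in place of $1/\pi$. Section~\ref{sec:concl} shows that $\beta=1/\pi$ and derives the other theorems.

\paragraph{Notation}
Write $A(w,r,R)=B(w,R)\setminus B(w,r)$ and $d(z)=\mathrm{dist}(z,\partial\calD)$. Constants $c,C>0$ may change from line to line. Crosscuts are replaced without comment by lattice paths at bounded distance. Standard facts on conformal maps (Koebe, Beurling, Wolff, Rad\'o) may be found in \cite{Pom}.

\section{Two spins}\label{sec:spin}

\subsection{Basic properties of the heights}

The weight of an edge is a log-concave function of the height difference. Hence $\mu_\calD^\xi$ satisfies the FKG inequality and is increasing in $\xi$. Running the heat-bath dynamics for $\xi$, $\xi'$ and $\xi+k$ with the same uniform variables shows that, for $k\in\mathbb N$,
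\begin{equation}\label{eq:coupling}
\xi\le\xi'\le\xi+k\quad\Longrightarrow\quad h\le h'\le h+k\ \text{ in some coupling.}
\end{equation}

Given the level lines, the jumps of $h$ across the loops are independent fair signs. A loop discovered from the outside leaves constant boundary conditions inside. If $\xi$ takes values in $\{0,\half,1\}$, the level lines ending on the boundary cut $\calD$ into regions with constant boundary value $0$ or $1$. Let $s(z)$ be the value of the region of $z$, and $N(z,w)$ the number of loops surrounding both $z$ and $w$. Then
\begin{equation}\label{eq:moments}
\bbE h(z)=\bbE s(z),\qquad \bbE[h(z)h(w)]=\bbE[s(z)s(w)]+\bbE N(z,w).
\end{equation}

Apply Theorem~\ref{thm:A} three times, inside successive loops, and ask for downward jumps. After increasing $\rho$ we obtain, for $\xi\le3$, $r\ge r_0$ and $B(z,\rho r)\subset\calD$,
\begin{equation}\label{eq:lowcircuit}
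\mu^\xi_\calD\big(\text{a circuit with $h\le0$ in $B(z,\rho r)$ surrounds }B(z,r)\big)\ge c.
\end{equation}

\subsection{Spin representation and FKG inequality}

A \emph{system} $S$ consists of a finite plane multigraph, parameters $x_e\in(0,1]$ and $y_e\in[0,1]$ on its edges, and prescribed values of a spin $\sigma$ at some sites. We require that, in any face with more than three sides, each edge has $y_e=0$ or has an endpoint where $\sigma=+$ is prescribed.

A pair $(\sigma,\tau)$ of $\pm$ configurations is weighted by a product over edges. The factor is $1$ if neither spin changes along $e$, $x_e$ if only $\sigma$ changes, $y_e$ if only $\tau$ changes, and $0$ if both change. The partition function $Z(S)$ is positive, as one sees by taking $\tau$ constant. Lattice edges have $x_e=y_e=x$. A \emph{wire} is an edge with $x_e=1$ and $y_e=0$.

For $m\in\bbZ+\half$, the \emph{encoding at level $m$} of $h$ is given by
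\[
\sigma=+\iff h\equiv m\pm\half \pmod 4,\qquad \tau=+\iff h\equiv m+1\pm\half\pmod 4.
\]
The boundary values $m$, $m+\half$, $m+1$ and $m+\frac32$ prescribe, respectively, $\sigma=+$, $\sigma=\tau=+$, $\tau=+$, and $(\sigma,\tau)=(-,+)$. For such boundary conditions, join the sites with prescribed $\tau$ by wires drawn in the outer face, and set $y_e=0$ on the edges between them. (A change from $m$ to a value above $m+\half$ will never occur at the tip of a slit.) This gives a system. Conditioned on $\tau=+$ at the wired sites, it is the encoding of $\mu_\calD^\xi$. Indeed, spins lift to heights because the inner faces are triangles.

An edge along which $\sigma$ does not change is declared \emph{cut} if $\tau$ changes along it, and with probability $y_e$ otherwise. Let $\omega$ be the set of cut edges, and $\omega^+$ the set of those with $\sigma=+$ at both ends. Given $(\sigma,\omega)$, the clusters of uncut edges receive independent fair values of $\tau$. Conditioning on $(\sigma,\omega)$ on a set of sites and the edges between them gives another system: prescribe $\sigma$ there, and set $y_e=1$ on cut edges and $y_e=0$ on the others.

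Let $H$ be the dual graph, and set $Y_H(y)=\sum_F\prod_{e\in F}y_e$, the sum being over even subgraphs $F$ of $H$. The edges along which $\tau$ changes form such a subgraph. By the condition on faces, no vertex of $H$ meets both a $++$ edge and a $--$ edge with positive $y$. Hence $\sigma$ has weight proportional to
\begin{equation}\label{eq:weight}
\Big(\prod_{e\text{ of type }+-}x_e\Big)\,Y_{H^+}(y^+\ind_{++})\,Y_{H^-}(y^-\ind_{--}),
\end{equation}
with $H^\pm=H$ and $y^\pm=y$. Given $\sigma$, the set $\omega^+$ of $++$ edges has weight
\[
2^{\mathrm{cyc}(\omega^+)}\prod_{e\in\omega^+}y^+_e\prod_{e\notin\omega^+}(1-y^+_e),
\]
where $\mathrm{cyc}$ is the cyclomatic number in $H^+$. These formulas make sense for arbitrary $H^\pm$ and $y^\pm$, and we use this freedom in comparisons.

\begin{lem}\label{lem:fkg}
The pair $(\sigma,\omega^+)$ is positively associated. Its law increases when prescriptions are raised, when $y^+$ is raised or vertices of $H^+$ are identified, and when $y^-$ is lowered or vertices of $H^-$ are split. One identification in $H^+$ changes probabilities by a factor at most $2$.
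\end{lem}

\begin{proof}
We have $Y_H(y)=\bbE[2^{\mathrm{cyc}}]$ for independent percolation with parameters $y$. The cyclomatic number is increasing and supermodular, so $Y_H$ is increasing and log-supermodular. An identification amounts to adding an edge with $y=1$, and increases $\mathrm{cyc}$ by $0$ or $1$.

If $y\le y'$, then
\begin{align*}
y\ind_{++}(\sigma\wedge\sigma')&=y\ind_{++}(\sigma)\wedge y'\ind_{++}(\sigma'),\\
y'\ind_{++}(\sigma\vee\sigma')&\ge y\ind_{++}(\sigma)\vee y'\ind_{++}(\sigma').
\end{align*}
The symmetric relations hold for $\ind_{--}$. The first factor of \eqref{eq:weight} is a ferromagnetic Ising weight. Thus \eqref{eq:weight} satisfies the FKG lattice condition and Holley's criterion. Given $\sigma$, the set $\omega^+$ is a random-cluster model with $q=2$ whose parameters increase with $\sigma$ and $y^+$. The statements for the pair follow.
\end{proof}

To \emph{close} a set $\calK$ of sites is to prescribe $\sigma=+$ on $\calK$ and its neighbours, and to set $y=1$ on the edges touching $\calK$. This raises the law and decouples $\calK$. Write $S_\calK$ for the system in which $\calK$ is deleted and its neighbours are prescribed $+$. The following Markov property is immediate from the weights. If $\calK$ is the cluster of a fixed set for the edges outside $\omega^+$, then conditionally on $\calK$ and on the configuration in it, the rest has the law of $S_\calK$.

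\subsection{Circuits and loops}

A set $U$ of sites of a system is \emph{regular} in a planar region $B$ if it can be identified with a set of sites of $\bbT\cap B$ in such a way that:
\begin{itemize}
\item the edges between sites of $U$ are lattice edges, and only sites next to $\partial B$ have other edges;
\item $\sigma=+$ is prescribed at the sites of $U$ that lack a lattice edge inside $B$, and nothing else is prescribed in $U$;
\item the missing edges lie in at most two faces.
\end{itemize}
Regularity is preserved by conditioning on $(\sigma,\omega)$ away from $U$.

\begin{lem}\label{lem:cuts}
\begin{itemize}
\item[(i)] Let $U$ be regular in $B(z,\rho r)$, with $r\ge r_0$. With probability at least $c$, some circuit of $\bbH$ in this ball surrounds $B(z,r)$ and crosses no edge of $U$ outside $\omega^+$.
\item[(ii)] Let $U$ be regular in $A(w,r,R)$, with $r\ge1$. The probability that a path of edges of $U$ outside $\omega^+$ crosses the annulus is at most $C(r/R)^c$.
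\end{itemize}
\end{lem}

\begin{proof}
(i) Identify the two faces, at the cost of a factor $2$. Consider the full lattice ball with $\sigma=-$ on its boundary and no constraint on $\tau$. Close in it the sites outside $U$, and treat the missing edges likewise. By Lemma~\ref{lem:fkg} the resulting law on $U$ is dominated by ours. Undoing the closing lowers it further.

We are left with the encoding at level $\half$ of the boundary condition $\frac52$. By \eqref{eq:lowcircuit}, with probability at least $c$ a circuit with $h\le0$ surrounds $B(z,r)$. It is enclosed by a loop separating heights $0$ and $1$, and all edges crossing this loop are in $\omega^+$.

(ii) Cover the middle circle of a dyadic annulus by boundedly many small balls. By (i) and the FKG inequality, the annulus is blocked with probability at least $c$, whatever $(\sigma,\omega)$ is elsewhere. Iterate over dyadic annuli.
\end{proof}

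\begin{lem}\label{lem:loops}
Consider zero boundary conditions.
\begin{itemize}
\item[(i)] If $B(z,R)\subset\calD$ and $r\ge1$, then with probability at least $1-C(r/R)^c$ some loop in $B(z,R)$ surrounds $B(z,r)$.
\item[(ii)] The number of loops that surround $z$ and are not contained in $B(z,r)$ has $L^2$ norm at most $C(1+\log^+(d(z)/r))$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Proceeding inwards, apply Lemma~\ref{lem:cuts}(i) alternately to $\sigma$ and $-\sigma$. Each pair of steps produces, with conditional probability at least $c$, circuits of both signs, and hence a loop between them.

(ii) Scales below a constant contribute boundedly many loops. By summing over dyadic scales, it suffices to show that if $d(z)\le r$, the number $N'$ of loops that surround $z$ and leave $B(z,r/2)$ has uniformly exponential tails.

Take first the free boundary condition $\half$, encoded at level $\half$. Cover the circle $\partial B(z,r/4)$, and a shortest segment from $z$ to $\partial\calD$, by small balls. With probability at least $c$, all of them are surrounded by circuits as in Lemma~\ref{lem:cuts}(i). The outermost of these circuits form a connected set that meets $\partial\calD$ and separates $z$ from $\partial B(z,r/2)$. Along this set $\sigma=+$, so the heights there lie in $\{0,1\}$.

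By \eqref{eq:coupling}, under zero boundary conditions there is, with probability at least $c$, such a set with $|h|\le1$. Each loop counted by $N'$ meets it, and so has inner height in $[-2,2]$. Given the loops, the inner heights perform a simple random walk. Thus $\bbP(N'\ge n_0)\le1-c/2$ for a constant $n_0$. Repeating the argument inside the $n_0$-th loop gives exponential tails.
\end{proof}

By \eqref{eq:coupling}, \eqref{eq:moments} and Lemma~\ref{lem:loops}(ii), for $0\le\xi\le1$,
\begin{equation}\label{eq:L2}
\bbE[h(\varphi)^2]\le C\iint|\varphi(z)\varphi(w)|\Big(1+\log^+\frac{d(z)}{|z-w|}\Big)\,dz\,dw.
\end{equation}

\subsection{Comparison between systems}

\begin{lem}\label{lem:sep}
Let $I$ and $O$ be sets of sites such that all edges leaving them are lattice edges with no endpoint prescribed $-$. Suppose that, with probability at least $p>0$, no path outside $\omega^+$ joins $I$ to $O$ or to a neighbour of $O$. Then
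\[
1\le\frac{Z(S)\,Z(S_{I\cup O})}{Z(S_I)\,Z(S_O)}\le\frac1p.
\]
\end{lem}

\begin{proof}
Let $E$ be the increasing event that all edges leaving $O$ are in $\omega^+$. On $E$ the weight factorises, so the ratio in the statement equals $\bbP_{S_I}(E)/\bbP_S(E)$. It is at least $1$ by Lemma~\ref{lem:fkg}.

Let $\calK\supset I$ be the cluster of $I$ for the edges outside $\omega^+$. If it avoids $O$ and its neighbours, the conditional probability of $E$ is $\bbP_{S_\calK}(E)\ge\bbP_{S_I}(E)$. Hence $\bbP_S(E)\ge p\,\bbP_{S_I}(E)$.
\end{proof}

\begin{cor}\label{cor:mix}
Suppose that two systems coincide on a set $W$ and on two successive lattice layers that separate $W$ from the rest. Suppose that in both systems each layer is crossed by a path outside $\omega^+$ with probability at most $\eps$, whatever $(\sigma,\omega)$ is elsewhere. Then the two laws of $(\sigma,\tau)$ on $W$ are within $C\eps$ in total variation.
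\end{cor}

\begin{proof}
Let $O$ be the part beyond the outer layer. A configuration $\zeta$ of $(\sigma,\omega)$ on $W$ and the inner layer has probability $c(\zeta)Z(S^\zeta)/Z(S)$. Here $S^\zeta$ is the conditioned system and $c(\zeta)$ is a local factor. By Lemma~\ref{lem:sep}, applied to $S^\zeta$ and to $S$, this equals $(1+O(\eps))\,c(\zeta)Z(S^\zeta_O)/Z(S_O)$. The main term is the same for both systems. If the inner layer is not crossed, $\zeta$ determines the conditional law of $\tau$ on $W$.
\end{proof}

\section{Crossing estimates up to the boundary}\label{sec:rsw}

A \emph{quad} is a domain whose boundary is divided into two \emph{lateral sides} $L,R$ and two \emph{ends}. We take the ends to be paths of sites that meet the lateral sides only at their extremities. The quad is \emph{$K$-long} if, for some $w$ and $r\ge1$, one end lies in $B(w,r)$ and the other lies outside $B(w,Kr)$.

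\begin{thm}[Strong RSW]\label{thm:rsw}
For every $\eps>0$ there exists $K$ with the following property. Suppose that a system contains a $K$-long quad, with lattice weights in its interior. Suppose that $\sigma=+$ is prescribed on its lateral sides and nothing else is prescribed in it. Then the ends are joined in the quad by a path with $\sigma=-$ with probability at most $\eps$.
\end{thm}

The lateral sides are allowed to be wired, which is the unfavourable case. For $x=1$, this is the boundary condition for which monotonicity is missing in \cite{GM}.

We will use a standard geometric fact; compare \cite[Prop.~2.6]{KS}.
\begin{quote}
$(*)$ If the extremal distance between the ends of a topological rectangle is large enough in terms of $K$, then it contains a sub-rectangle, with lateral sides in the original ones, whose ends lie on concentric circles with ratio of radii $K$.
\end{quote}
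Indeed, let $\ell$ be the least diameter of a crosscut between the lateral sides. If a curve of diameter $O(K\ell)$ joined the ends, the Euclidean metric on its $\ell$-neighbourhood would bound the extremal distance by $O(K^2)$. Otherwise, circles around a point of the optimal crosscut provide the sub-rectangle. In our applications $\ell$ is at least of the order of the mesh, or else the rectangle cannot be crossed by the paths under consideration.

\subsection{Free boundary conditions}

\begin{lem}\label{lem:free}
There exists $c>0$ with the following property. If $L$ and $R$ are disjoint boundary arcs of a domain $\calD$, at extremal distance at most $1$, then
\[
\mu_\calD^{1/2}(\text{$L$ and $R$ are joined by a path with $h\le0$})\ge c.
\]
\end{lem}

\begin{proof}
Choose a conformal map $f:\bbD\to\calD$ under which both arcs have preimages of length at least $c$, and set $z=f(0)$. By the symmetry $h\mapsto1-h$, each site has $h\le0$ with probability $\half$. If $d(z)$ is bounded by a constant, Beurling's estimate gives a path of bounded length from $L$ to $R$, and the FKG inequality concludes. The same applies if some site lies along both arcs. We assume that neither is the case.

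Let $\mathcal C_L$ be the set of sites joined to $L$ by paths with $h\le0$. Let $A_L(v)$ be the decreasing event that $\mathcal C_L$ meets every path from $v$ to a boundary site not on $L$. Define $\mathcal C_R$ and $A_R(v)$ similarly.

On $A_L(z)\cap A_R(z)$ the sets $\mathcal C_L$ and $\mathcal C_R$ intersect. Otherwise, follow a path from $z$ to the boundary until it first meets one of them, say $\mathcal C_L$, and continue inside $\mathcal C_L$ to $L$. This contradicts $A_R(z)$. By the FKG inequality it thus suffices to prove that $\mu^{1/2}_\calD(A_L(z))\ge c$.

\medskip\noindent\textbf{Step 1: A point near $L$.}
Let $\zeta$ be the midpoint of $f^{-1}(L)$, and let $z'=f((1-t)\zeta)$ for a small constant $t$. Write $h(\varphi)$ for the average of $h$ over $B(z',d(z')/2)$. Raise the boundary condition to $1$ off $L$, and encode at level $\half$.

By $(*)$, a long quad with lateral sides in $L$ separates the ball from the rest of the boundary. Explore the cluster of the boundary sites off $L$, for the edges outside $\omega^+$. By Lemma~\ref{lem:cuts}(ii), it fails to cross the quad with probability at least $1-\eps(t)$, where $\eps(t)\to0$ as $t\to0$. In that case the ball lies in an unexplored domain that touches $L$, and whose boundary condition is therefore $\half$. The conditional mean of $h(\varphi)$ is then $\half$.

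By \eqref{eq:L2} and Cauchy--Schwarz, $\bbE h(\varphi)\le\half+C\sqrt{\eps(t)}\le\frac34$ for $t$ small. By \eqref{eq:moments}, some site $v$ of the ball has $\bbP(s(v)=0)\ge\frac14$. If $s(v)=0$, the sites along the boundary of the region of $v$ have height $0$ and are attached to $L$, so $A_L(v)$ occurs. By monotonicity, $\mu^{1/2}_\calD(A_L(v))\ge\frac14$.

\medskip\noindent\textbf{Step 2: Moving the point.}
If $A_L(v)$ occurs and a circuit with $h\le0$ surrounds both $v$ and $v'$, then $A_L(v')$ occurs. Indeed, either the circuit belongs to $\mathcal C_L$, or $\mathcal C_L$ avoids the circuit and its interior.

By Koebe's theorem, $v$ is linked to $z$ by a bounded number of points $v_i$, with $|v_{i+1}-v_i|\le d(v_i)/(4\rho)$ and $d(v_i)\ge c\,d(z)$. The FKG inequality and \eqref{eq:lowcircuit} give $\mu^{1/2}_\calD(A_L(z))\ge c$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rsw}}

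\begin{proof}
By Lemma~\ref{lem:fkg}, the worst case is the quad alone, with $\sigma=-$ on its ends, with no identification of boundary vertices in $H^+$, and with all of them identified in $H^-$. This is the two-spin model with wires along $L$ and, separately, along $R$.

Given $(\sigma,\omega)$, we have $\tau=+$ on $L\cup R$ with probability at least $\frac14$. Under this conditioning the spins encode, at level $-\half$, the boundary condition equal to $0$ on the lateral sides and $\frac32$ on the ends. A path with $\sigma=-$ issued from an end has heights in $\{1,2\}$. Now raise the lateral values to $\half$. It suffices to show that, for this last boundary condition, $L$ and $R$ are joined by a path with $h\le0$ with probability close to one.

We change to the encoding at level $\half$, for which the lateral sides are free. Fix a large $n$ and then a large $K_0$. If $K$ is large, there are successive crosscuts $\alpha_0,\dots,\alpha_{3n}$ from $L$ to $R$, lying on circles around $w$ whose radii increase by factors $K_0$.

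Explore the cluster of the sites along $\alpha_0,\alpha_3,\dots,\alpha_{3n}$, for the edges outside $\omega^+$. By Lemma~\ref{lem:cuts}(ii), with probability at least $1-CnK_0^{-c}$ it avoids all the $n$ pieces between $\alpha_{3j+1}$ and $\alpha_{3j+2}$. These pieces then lie in distinct unexplored domains. Each such domain touches $L$, so it has boundary condition $\half$, and the domains are conditionally independent.

In each of them, circular arcs show that the lateral sides of the piece are at extremal distance at most $2\pi/\log K_0\le1$. By Lemma~\ref{lem:free}, the desired path is absent with probability at most $CnK_0^{-c}+(1-c)^n$.
\end{proof}

\subsection{Consequences for the heights}

\begin{cor}\label{cor:rsw}
Let $K=K(\eps)$ be as in Theorem~\ref{thm:rsw}. Let $\xi\le1$ be integer-valued. Suppose that $\calD$ contains a $K$-long quad whose lateral sides lie on the boundary and have $\xi=0$. Then the quad is crossed by a path with $h\ge1$ with probability at most $\eps$.
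\end{cor}

\begin{proof}
Replace $\xi$ by $\xi\vee0$ and encode at level $-\half$. If there is a crossing with $h\ge1$, the one closest to $L$ has $h=1$, and hence $\sigma=-$.
\end{proof}

\begin{cor}\label{cor:influence}
Let $\xi$ be integer-valued, with $|\xi-k|\le1$, and equal to $k$ on an arc $J'$. Let $J\subset J'$ be a sub-arc cut off by a lattice crosscut. Suppose that a $K(\eps)$-long quad with lateral sides in $J'\setminus J$ separates $J$ from $z$ and from the rest of the boundary. Then changing $\xi$ by $\pm1$ on $J$ changes $\bbE h(z)$ by at most $4\eps$.
\end{cor}

\begin{proof}
By monotonicity it suffices to compare $\xi+\ind_J$ with $\xi-\ind_J$. Under either one, Corollary~\ref{cor:rsw} shows that with probability at least $1-\eps$ the level line issued from one end of $J$ does not cross the quad. It then ends at the other end of $J$.

Reflecting the heights about $k$ between this line and $J$ is a weight-preserving bijection between the two events, and it does not change $h(z)$. Both events are determined by the level lines that end on the boundary. Given these lines, the mean of $h(z)-k$ lies in $[-1,1]$.
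\end{proof}

\section{The free field in rough domains}\label{sec:gff}

\begin{prop}\label{prop:gff}
Theorem~\ref{thm:gff} holds with $\beta$ in place of $1/\pi$.
\end{prop}

We work on the lattice of mesh $\delta$. Set $\calE(\psi)=2\pi\int|\nabla\psi|^2$ and $G(\varphi)=\iint\varphi(z)G_D(z,w)\varphi(w)$. By \eqref{eq:L2} we may pass to a subsequence along which
\[
\chi(\varphi)=\lim_{\delta\to0}\bbE\big[e^{ih(\varphi)}\big]
\]
exists for all bounded $\varphi$ with compact support in $D$. The convergence of the means will also follow from \eqref{eq:L2}.

The plan is to cut the boundary into three pieces and move them to one side of a line. A line may meet a rough boundary in a fractal set. We avoid this by detaching most of the domain from the plane.

\subsection{Preparation: grafts and reflection positivity}

A \emph{graft} is the following modification of the lattice. Delete the edges that cross a simple path of $\delta\bbH$. In the face so created, attach a finite plane graph to the sites on one side of the path. Add prescriptions, on the new sites and along the path, so that the result is a system. The attached graph may be arbitrarily large. We regard it as located on the path.

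Let $\bM$ be a finite family of disjoint grafts. Let $Z_\Lambda(\bM)$ be the partition function of a large lattice domain $\Lambda$ with these grafts and with $\sigma=+$ on its boundary. By Lemmas~\ref{lem:cuts} and~\ref{lem:sep} and Corollary~\ref{cor:mix}, the limit
\[
[\bM]=\lim_{\Lambda\uparrow\bbT}Z_\Lambda(\bM)/Z_\Lambda(\emptyset)
\]
and the limiting expectation $\bbE_\bM$ exist and do not depend on the exhaustion. They are therefore invariant under the symmetries of the lattice.

Suppose that $M_1,\dots,M_k$ are located in convex sets of bounded diameter, at mutual distances at least $\eta$. Then, with constants independent of $\delta$,
\begin{equation}\label{eq:ratio}
c\prod_j[M_j]\le[M_1,\dots,M_k]\le C\prod_j[M_j].
\end{equation}
Indeed, by Lemma~\ref{lem:cuts}(i) and the FKG inequality, a collar around the first convex set is blocked with probability at least $c$. Apply Lemma~\ref{lem:sep} to the four systems with or without $M_1$ and with or without the other grafts, and iterate.

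Let $\theta$ be the reflection in a line formed by edges of $\delta\bbT$. Consider pairs $A=(\bM,F)$, where $F$ is a bounded function of finitely many spins and everything is located on one given side of the line. Define
\[
\langle A,A'\rangle=[\theta\bM\cup\bM']\;\bbE_{\theta\bM\cup\bM'}\big[\overline{\theta F}\,F'\big].
\]
This form is positive semi-definite on the span of such pairs. To see it, take $\Lambda$ symmetric and condition on the spins along the line.

In the next lemma, the grafts are bounded in number and separated as in \eqref{eq:ratio}, and the functions are uniformly bounded.

\begin{lem}\label{lem:move}
Let $(\bM,F)$ and $(\bM',F')$ lie on opposite sides of a strip of fixed positive width, parallel to a lattice direction. Let $\mathbf n$ be the unit normal pointing towards $(\bM',F')$. Let $g_\delta(v)$ be the value of
\[
\frac{[\bM\cup\bM']\;\bbE_{\bM\cup\bM'}[FF']}{\prod_{M\in\bM\cup\bM'}[M]}
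\]
after $(\bM',F')$ is translated by $v$. Suppose that, for every large enough $t$, $g_\delta(v_\delta)\to0$ whenever lattice vectors $v_\delta$ converge to $t\mathbf n$. Then $g_\delta(0)\to0$.
\end{lem}

\begin{proof}
Let $\mathsf T$ be the translation by the lattice vector $\sqrt3\delta\mathbf n$. It is symmetric for the form above. It is non-negative, by reflection in the next lattice line. By \eqref{eq:ratio}, $\|\mathsf T^kA\|$ is bounded in $k$. Repeated use of Cauchy--Schwarz then shows that $\mathsf T$ is a contraction.

Take the reflection line a quarter of the way across the strip. Pull $(\bM',F')$ back by $k_\delta$ steps, amounting to about half the width of the strip. The spectral theorem gives
\[
g_\delta\big((j-1)k_\delta\sqrt3\delta\mathbf n\big)=\int_0^1\lambda^j\,d\nu_\delta(\lambda),\qquad j\ge1.
\]
By \eqref{eq:ratio}, the complex measures $\nu_\delta$ have bounded total variation. By assumption the integrals tend to $0$ for all $j\ge j_0$. The function $\lambda$ is a uniform limit on $[0,1]$ of polynomials divisible by $\lambda^{j_0}$. Hence the integral for $j=1$ also tends to $0$.
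\end{proof}

\subsection{Markov property of the limit}\label{sec:markov}

Let $T$ be an open equilateral triangle with $\overline T\subset D$, whose sides are parallel to the lattice directions. Write $\ell_1,\ell_2,\ell_3$ for the lines of its sides and $\mathbf n_1,\mathbf n_2,\mathbf n_3$ for the outward normals.

From $\ell_1\cap\ell_2$ draw three rays: both halves of $\ell_1$, and the half of $\ell_2$ that runs along $T$. Stop them at the points $e_1,e_2,e_3$ where they first leave $D$. We call the union of $\overline T$ and these three segments the \emph{tripod}. The triangle is \emph{admissible} if no segment ends at the prime end of a marked point. This excludes only finitely many lines $\ell_1,\ell_2$.

\begin{prop}\label{prop:markov}
Let $T$ be admissible and $\psi\in C_c^\infty(T)$. If $\varphi$ is bounded, has compact support in $D$ and vanishes on $T$, then
\[
\chi(\varphi+\Delta\psi)=\chi(\varphi)\,e^{-\beta^2\calE(\psi)/2}.
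\]
\end{prop}

\begin{proof}
By \eqref{eq:L2} we may assume that $\varphi$ vanishes near the tripod. Set
\[
X=e^{ih(\Delta\psi)}-e^{-\beta^2\calE(\psi)/2}.
\]
Since $\int\Delta\psi=0$, this is a function of the spins in $T$. We must show that $\bbE[Xe^{ih(\varphi)}]\to0$. Below, $t$ is a small parameter and $o_t(1)$ tends to $0$ when $\delta\to0$ and then $t\to0$.

\medskip\noindent\textbf{Step 1: Freeing three arcs.}
For $1\le i\le3$ and $1\le k\le4$, let $\alpha_i^k$ be the arc of $\partial B(e_i,t^k)\cap\calD_\delta$ that crosses the $i$-th segment. It is a crosscut. Let $J_i^k$ be the boundary arc that it separates from $T$. By Beurling's estimate, for $t$ and then $\delta$ small, $\xi$ is constant on $J_i^1$ and the parts cut off avoid the support of $\varphi$.

Change the boundary value to $0$ on each $J_i^2$, and then to $-1$ on each $J_i^3$. By Corollary~\ref{cor:influence}, these six changes alter the mean of $h$ by $o_t(1)$ on compact sets. Let $\xi'$ be the intermediate condition, with $-\half$ on each $J_i^3$. Then $\xi'\le\xi$ and the means differ by $o_t(1)$. By the monotone coupling, it suffices to show that $\bbE[Xe^{ih(\varphi)}]=o_t(1)$ under $\xi'$.

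Encode at level $-\half$. Three arcs with $\tau=+$ lie between the free arcs $J_i^3$. Let $S$ be the system in which each of these three arcs is wired separately. The event that all three have $\tau=+$ has probability at least $\frac18$, and conditioning on it gives $\mu^{\xi'}_{\calD_\delta}$.

\medskip\noindent\textbf{Step 2: Grafting.}
Remove from $\calD_\delta$ the parts beyond the crosscuts $\alpha_i^4$. Let $\mathcal N$ be the $\eta$-neighbourhood of the tripod in what remains. Here $\eta>0$ is independent of $\delta$, and so small that $\mathcal N$ avoids the support of $\varphi$ and stays compactly inside $D$. Removing $\mathcal N$ leaves three simply connected pieces $\Pi_1,\Pi_2,\Pi_3$. Each contains one of the wired arcs and faces one of the three sides of $\mathcal N$.

In the full lattice, delete the edges crossing the $j$-th side of $\mathcal N$, and attach $\Pi_j$ to $\mathcal N$ exactly as in $\calD_\delta$. Prescribe $\sigma=+$ at all sites of the new face other than those of the wired arc, which keep their prescriptions. This is a graft $M_j$. Thus $\mathcal N$ communicates with the rest of the plane only through the ends of its three arms.

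Each graft is located at distance at least $\eta/2$ from the complement of a convex region. For $M_1$ this is the region beyond $\ell_1$. For $M_2$ it is the region beyond $\ell_2$ but not $\ell_1$. For $M_3$ it is the region beyond $\ell_3$ but not $\ell_1$ or $\ell_2$. In particular \eqref{eq:ratio} applies.

Let $Y_j$ be $e^{ih(\varphi\ind_{\Pi_j})}$ times the indicator that $\tau=+$ on the wired arc of $\Pi_j$. The heights in $\Pi_j$ are lifted from that arc, so $Y_j$ depends only on the spins in $\Pi_j$. Put $Y=Y_1Y_2Y_3$ and $\bM=(M_1,M_2,M_3)$.

The grafted system coincides with $S$ up to the crosscuts $\alpha_i^4$. In both, the quads between $\alpha_i^3$ and $\alpha_i^4$ have free lateral sides and are regular in the corresponding annuli. Lemma~\ref{lem:cuts}(ii) and Corollary~\ref{cor:mix} give
\[
\bbE_S[XY]=\bbE_\bM[XY]+o_t(1).
\]
It remains to prove that $\bbE_\bM[XY]\to0$ as $\delta\to0$, for fixed $t$ and $\eta$.

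\medskip\noindent\textbf{Step 3: Moving the grafts.}
Let $g_\delta(v_1,v_2)$ be the value of $[\bM]\,\bbE_\bM[XY]/\prod_j[M_j]$ after $(M_1,Y_1)$ is translated by $v_1$ and $(M_2,Y_2)$ by $v_2$. Say that $g$ \emph{vanishes} at a pair of vectors if it tends to $0$ along all lattice approximations of that pair. By \eqref{eq:ratio} we need to show that $g$ vanishes at $(0,0)$. Take
\[
v_1=p\mathbf n_1-p'\mathbf n_2,\qquad v_2=q\mathbf n_2-q'\mathbf n_1,\qquad 1\ll p\ll p'\ll q\ll q'.
\]
As $\mathbf n_i\cdot\mathbf n_j=-\half$ for $i\neq j$, all three grafts now lie beyond $\ell_3$. Let $\theta$ be the reflection in the lattice line closest to $\ell_3$. Cauchy--Schwarz and \eqref{eq:ratio} give
\[
|g_\delta|^2\le C\,\bbE_\emptyset\big[X\,\overline{\theta X}\big].
\]
By Corollary~\ref{cor:mix}, the right-hand side is close, uniformly in $\delta$, to its value in a large disc with zero boundary conditions. There Theorem~\ref{thm:B} applies. For the field $\beta\Gamma$, the values at $\Delta\psi$ and $\Delta(\theta\psi)$ are independent Gaussians of variance $\beta^2\calE(\psi)$, because $\psi$ and $\theta\psi$ have disjoint supports. Hence the right-hand side tends to $0$, and $g$ vanishes at $(v_1,v_2)$.

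We now apply Lemma~\ref{lem:move} four times.
\begin{itemize}
\item For large $q$, the graft $M_2+q\mathbf n_2$ lies further in direction $-\mathbf n_1$ than everything else. So we may set $q'=0$.
\item A strip along $\ell_2$ separates $M_2$ from $X$, $M_3$ and $M_1+v_1$. So we may set $q=0$.
\item For large $p$, the graft $M_1+p\mathbf n_1$ lies further in direction $-\mathbf n_2$ than everything else. So we may set $p'=0$.
\item A strip along $\ell_1$ separates $M_1$ from the rest. So we may set $p=0$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gff}}

\begin{proof}
\textbf{Step 1: Invariance.}
We claim that, for all $\varphi,\psi\in C_c^\infty(D)$,
\begin{equation}\label{eq:inv}
\chi(\varphi+\Delta\psi)\,e^{\beta^2G(\varphi+\Delta\psi)/2}=\chi(\varphi)\,e^{\beta^2G(\varphi)/2}.
\end{equation}
By a partition of unity, assume that $\psi$ is supported in an admissible triangle $T'$. Let $v\in H_0^1(T')$ solve $\Delta v=\varphi$ in $T'$. Choose $\psi_1\in C_c^\infty(T')$ with $\calE(v-\psi_1)<\eps$. Choose an admissible $T$, with $\overline T\subset T'$, containing the supports of $\psi$ and $\psi_1$. Finally, choose $\psi_0\in C_c^\infty(T')$ equal to $v$ on $T$, with $\calE(v-\psi_0)<\eps$.

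The function $\varphi'=\varphi-\Delta\psi_0$ vanishes on $T$. By Proposition~\ref{prop:markov} for $T'$, the limit of $h(\Delta(\psi_0-\psi_1))$ is Gaussian with variance $O(\eps)$. By the same proposition for $T$,
\[
\chi(\varphi+\Delta\psi)=\chi(\varphi')\,e^{-\beta^2\calE(\psi_1+\psi)/2}+O(\sqrt\eps),
\]
and the same holds with $\psi$ replaced by $0$. Let $\eps\to0$. Since
\[
\calE(v+\psi)-\calE(v)=\calE(\psi)-4\pi\!\int\!\varphi\psi=G(\varphi+\Delta\psi)-G(\varphi),
\]
we obtain \eqref{eq:inv}.

\medskip\noindent\textbf{Step 2: Boundary values.}
Use the coordinate $\zeta\in\bbD$ given by $f$. Let now $v$ solve $\Delta v=\varphi$ in $D$ with zero boundary values. Let $\vartheta_t$ be a smooth radial cutoff, equal to $1$ for $|\zeta|\le1-2t$ and to $0$ for $|\zeta|\ge1-t$. Set $\varphi_t=\varphi-\Delta(\vartheta_tv)$.

For small $t$, the measure $\varphi_t(z)dz$ is carried by the annulus $1-2t\le|\zeta|\le1-t$, and has density $O(1/t)$ in the coordinate $\zeta$. Moreover $G(\varphi_t)=O(t)$ and $u(\varphi_t)=u(\varphi)$. By \eqref{eq:inv}, it suffices to show that
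\begin{equation}\label{eq:bv}
\lim_{t\to0}\limsup_{\delta\to0}\bbE\big[(h-u)(\varphi_t)^2\big]=0.
\end{equation}

For $z=f(\zeta)$ and $w=f(\zeta')$ with $\zeta,\zeta'$ in the annulus, \eqref{eq:moments} gives
\[
\bbE\big[(h-u)(z)\,(h-u)(w)\big]=\bbE\big[(s-u)(z)\,(s-u)(w)\big]+\bbE N(z,w).
\]
By Lemma~\ref{lem:loops}(ii) and Koebe's theorem, $\|N(z,w)\|_2\le C(1+\log^+(t/|\zeta-\zeta'|))$. So the pairs for which $\zeta$ is within $\eps$ of $\zeta'$ or of a marked point contribute $O(\eps+t)$.

Consider another pair, with $\zeta$ near the arc of value $0$; the other case follows from $h\mapsto1-h$. Take the half-annulus of radii $4t$ and $\eps/2$ centred at $\zeta/|\zeta|$. Its image is crossed by a path with $h\ge1$ if $s(z)=1$. It is also crossed if $s(z)=0$ and the outermost loop surrounding $z$ and $w$ exists and jumps upwards. By $(*)$ and Corollary~\ref{cor:rsw}, $\bbP(s(z)=1)$ and $\bbP(N(z,w)\ge1)$ tend to $0$ with $t$. So does $u(z)$. Cauchy--Schwarz now gives \eqref{eq:bv}.

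Thus $\chi(\varphi)=e^{iu(\varphi)-\beta^2G(\varphi)/2}$ for smooth $\varphi$, and by \eqref{eq:L2} for bounded $\varphi$.
\end{proof}

\section{Conclusions}\label{sec:concl}

\subsection{The interface and the value of $\beta$}

We use the following result of Kemppainen and Smirnov \cite[Thm.~1.5, Cor.~1.7 and Prop.~2.6]{KS}. Consider, at any stopping time, the topological rectangles of the slit domain whose lateral sides lie on the same boundary arc. Suppose that each of those with large enough modulus is crossed by the rest of the curve with conditional probability at most $\half$. Then the images of the curves in the disc are tight for the uniform distance. Every subsequential limit is a Loewner curve, and the driving functions converge along with the curves and have exponential moments.

\begin{proof}[Proof of Theorem~\ref{thm:curves}(i) and Theorem~\ref{thm:gff}]
Given an initial part of the interface, the slit domain carries Dobrushin boundary conditions. The hypothesis above therefore follows from $(*)$ and Corollary~\ref{cor:rsw}, applied to $h$ or $1-h$. By Rad\'o's theorem the uniformising maps converge uniformly on $\overline\bbD$. It remains to identify the driving function $W$ of a subsequential limit.

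Use the upper half-plane as coordinate, with the value $1$ on the negative axis, and let $g_t$ be the Loewner maps. Let $\varphi\ge0$ be a smooth bump of mass one in $D$, radial about the point with coordinate $z$. The conditional expectation of $h(\varphi)$ given the initial part of the interface is a martingale. Stop it before the curve approaches the support of $\varphi$.

The slit domains then range over a precompact family, so Proposition~\ref{prop:gff} applies to them uniformly. By the mean value property,
\[
u_t(z)=\tfrac1\pi\arg(g_t(z)-W_t)
\]
is a martingale up to the stopping time. As $z\to\infty$,
\[
\log(g_t(z)-W_t)=\log z-\frac{W_t}z+\frac{4t-W_t^2}{2z^2}+O\Big(\frac{(1+\sup_{r\le t}|W_r|)^3}{|z|^{3}}\Big).
\]
Hence $W_t$ and $W_t^2-4t$ are martingales. By L\'evy's theorem, the limit is $\SLE_4$.

Fix $t>0$ so small that the curve cannot approach the support of $\varphi$ by time $t$. Let $G_t$ be the Green function of the slit domain. Proposition~\ref{prop:gff}, applied at times $0$ and $t$, gives
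\[
e^{i\lambda u_0(\varphi)-\lambda^2\beta^2G_0(\varphi)/2}=\bbE\big[e^{i\lambda u_t(\varphi)-\lambda^2\beta^2G_t(\varphi)/2}\big],\qquad\lambda\in\mathbb R.
\]
The terms of order $\lambda^2$ yield $\Var(u_t(\varphi))=\beta^2\,\bbE[G_0(\varphi)-G_t(\varphi)]$. On the other hand, with $P_t(z)=\mathrm{Im}\,\frac2{g_t(z)-W_t}$, It\^o's formula for $\SLE_4$ gives
\[
d\langle u(z),u(w)\rangle_t=\pi^{-2}P_t(z)P_t(w)\,dt=-\pi^{-2}\,dG_t(z,w).
\]
Since $G_t(\varphi)<G_0(\varphi)$, we conclude that $\beta=1/\pi$.
\end{proof}

\subsection{Convergence of the loops}

We use a theorem of Aru, Sep\'ulveda and Werner \cite[Prop.~1]{ASW}, in which the height gap $2\lambda$ equals $\pi$ with our normalisation. Let $A\subset D$ be a random relatively closed set with $A\cup\partial D$ connected, and attach a sign $\varepsilon_O$ to each component $O$ of $D\setminus A$. Suppose that, given these data, $\Gamma_D$ is the sum of $\pi\sum_O\varepsilon_O\ind_O$ and of independent Dirichlet GFFs in the components. Then the boundaries of the components form a $\CLE_4$ and, given $A$, the signs are independent and fair.

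Recall also that the loops of nested $\CLE_4$ are Jordan curves, and that only finitely many have diameter greater than any given $\eps>0$ \cite{SW}.

Under zero boundary conditions, let $O_\delta(z)$ be the interior of the outermost loop surrounding $z$, and $\varepsilon_\delta(z)$ its jump.

\begin{prop}\label{prop:kernels}
In the setting of Theorem~\ref{thm:gff} with zero boundary conditions, the family $(O_\delta(z),\varepsilon_\delta(z))_{z\in D\cap\mathbb Q^2}$ converges in law, in the Carath\'eodory sense, to the corresponding family $(O(z),\varepsilon(z))$ for $\CLE_4$ with independent fair signs. Moreover, in a coupling realising this convergence, for all $z,z'$,
\begin{equation}\label{eq:nopinch}
\bbP\big(O_\delta(z)=O_\delta(z')\text{ and }O(z)\ne O(z')\big)\to0.
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:loops}(i), $O_\delta(z)$ contains a small ball around $z$ with high probability. So the family is tight. Take a subsequential limit, jointly with the field. The limiting sets $O(z)$ are simply connected, and any two are equal or disjoint. By the same lemma they cover almost every point of $D$. Let $A$ be the complement of their union. Then $A\cup\partial D$ is connected.

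Condition on the outermost loops and their jumps. By Theorem~\ref{thm:gff}, the field in each $O(z)$ converges to $\varepsilon(z)+\Gamma_{O(z)}/\pi$.

These limits are independent for distinct sets, even if two of them come from the same discrete loop. Indeed, by Wolff's lemma two such sets are separated in $O_\delta(z)$ by a crosscut whose diameter tends to $0$. Reveal the loops that meet this crosscut. By Corollary~\ref{cor:rsw}, applied to $\pm(h-\varepsilon_\delta(z))$, with probability tending to one none of them reaches a given compact subset of a limiting set. The two sets are then the limits of distinct unexplored domains with constant boundary conditions. The same argument separates any finite number of sets.

By \eqref{eq:L2}, the part of $h(\varphi)$ coming from a set of small area is small in $L^2$. Hence the limiting field $\Gamma_D/\pi$ satisfies the hypothesis of \cite{ASW}, which identifies the limit. Finally,
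\[
\bbP(O_\delta(z)=O_\delta(z'))=\bbE[\varepsilon_\delta(z)\varepsilon_\delta(z')]+o(1)\longrightarrow\bbE[\varepsilon(z)\varepsilon(z')]=\bbP(O(z)=O(z')).
\]
On $\{O(z)=O(z')\}$ the discrete sets are eventually equal, so \eqref{eq:nopinch} follows.
\end{proof}

Carath\'eodory convergence does not detect thin parts of loops. The next lemma excludes them.

\begin{lem}\label{lem:fat}
In the setting of Theorem~\ref{thm:curves}(ii), for every $\eps>0$ there exists $\eta\in(0,\eps/10)$ such that the following holds with probability at least $1-\eps$, for all small $\delta$. Every arc of diameter $\eps$ of an outermost loop has a point that is joined, by a segment of length at most $3\eta$ inside the loop, to a ball of radius $\eta$ inside the loop.
\end{lem}

\begin{proof}
The uniformising maps converge uniformly on $\overline\bbD$. An arc of diameter $\eps$ in a thin enough boundary layer therefore crosses the image of one of a fixed number of half-annuli centred on $\partial\bbD$, whose moduli are as large as we wish. By Corollary~\ref{cor:rsw} for $\pm h$, this is unlikely.

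We may thus assume that each arc crosses, in the short direction, one of a fixed finite family of $r\times10r$ rectangles compactly contained in $D$, while staying at distance $r$ from the short sides. Here $r$ depends only on $\eps$. Fix one rectangle. By symmetry, suppose that the crossing goes from left to right, that the inside of the loop is above it, and that the jump is $+1$.

Encode at level $-\half$, so that the loop is a wall of $\sigma$. Let $\gamma_1,\gamma_2,\dots$ be the walls of $\sigma$ crossing the rectangle from left to right, ordered from the bottom. Reveal $\sigma$ below and along $\gamma_k$. Let $p$ be the highest point of $\gamma_k$ in the central vertical strip of width $r/2$. Stop if $p$ is within $r/2$ of the top.

Otherwise, a segment of length at most $3\eta$ above $\gamma_k$ joins $p$ to a ball of radius $\eta$ above $\gamma_k$. Consider the arcs above $\gamma_k$ of the circles of radii $7\eta$ and $r/5$ around $p$ that meet the vertical half-line above $p$. Together with $\gamma_k$ they bound a quad, and $\sigma$ is constant on its lateral sides.

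By Theorem~\ref{thm:rsw} for $\sigma$ or $-\sigma$, no wall crosses this quad with conditional probability at least $1-\eps'(\eta)$, where $\eps'(\eta)\to0$ as $\eta\to0$. In that case the segment and the ball are met neither by $\gamma_{k+1}$ nor by the rest of the loop containing $\gamma_k$.

Apply this first with a fixed $\eta_0$ such that $\eps'(\eta_0)\le\half$. Each step then produces, with conditional probability at least $\half$, a ball of radius $\eta_0$ between $\gamma_k$ and $\gamma_{k+1}$. These balls are disjoint, so the expected number of steps is bounded uniformly in $\delta$. A union bound over the steps, with $\eta$ small, concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}(ii)]
Work in the coupling of Proposition~\ref{prop:kernels}. Fix $\eps$, take $\eta$ from Lemma~\ref{lem:fat}, and let $\mathcal Z$ be a finite $\eta/2$-net of rational points. With high probability, the conclusion of the lemma holds and the event in \eqref{eq:nopinch} fails for all $z,z'\in\mathcal Z$. Then every outermost loop of diameter greater than $\eps$ is $\partial O_\delta(z)$ for some $z\in\mathcal Z$, and distinct such loops have distinct limits.

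Suppose that a very short crosscut of $O_\delta(z)$ separates from $z$ a region of diameter greater than $10\eps$. The boundary of that region contains an arc of the loop of diameter $\eps$, at distance at least $\eps$ from the crosscut. By Lemma~\ref{lem:fat} the region contains some $z'\in\mathcal Z$, and so $O(z')=O(z)$. But then $z$ and $z'$ are joined by a fixed path that stays away from $\partial O_\delta(z)$. A short enough crosscut cannot meet this path, which is a contradiction.

By Wolff's lemma, the conformal maps $\bbD\to O_\delta(z)$ are therefore equicontinuous in probability. So they converge uniformly on $\overline\bbD$, and the outermost loops converge to $\CLE_4$ in the uniform distance.

Their interiors satisfy the hypotheses of the theorem again. By induction, the first $k$ generations converge for every $k$. For large $k$, all loops of generation $k$ are small with high probability, and hence so are all later ones.
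\end{proof}

\subsection{Proof of Theorem~\ref{thm:var}}

\begin{proof}
\textbf{(i)} The height $h(0)$ is a sum of $N$ independent signs, where $N$ is the number of loops surrounding $0$. It suffices to prove that
\begin{equation}\label{eq:lln}
\bbE\big|\pi^2N-\log n\big|=o(\log n).
\end{equation}
Let $\calD=\calD_0\supset\calD_1\supset\dots\supset\calD_N$ be the interiors of these loops. Let $r_j$ be their conformal radii seen from $0$, with $r_{N+1}=1$. Fix $M$ and $\eps$, and then a large $R$. Let $N'$ be the first $j$ with $r_j\le R$, so that $|N-N'|\le CR$.

For $j<N'$ put $\Delta_j=\log(r_j/r_{j+1})$. By Lemma~\ref{lem:loops}(i), given $\calD_j$ this variable has uniformly exponential tails. Call $j$ \emph{good} if $\calD_j\subset B(0,Mr_j)$. For $\CLE_4$, the decrement of the logarithm of the conformal radius has mean $\pi^2$ \cite{SSW}. By Proposition~\ref{prop:kernels} and compactness, if $R$ is large enough,
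\[
\big|\bbE[\Delta_j\,|\,\calD_j]-\pi^2\big|\le\eps\qquad\text{for all good }j<N'.
\]

For dyadic $r$, the number of $j$ with $r_j\in[r,2r]$ has bounded $L^2$ norm, by Lemma~\ref{lem:loops}(ii) applied inside the first such loop. All these $j$ are good if some loop in $B(0,Mr)$ surrounds $B(0,3r)$. For $r\le n/M$ this fails with probability at most $CM^{-c}$. So the expected number of bad indices is at most $CM^{-c/2}\log n+C\log M$.

The martingale $\sum_{j<N'}(\Delta_j-\bbE[\Delta_j\,|\,\calD_j])$ has variance $O(\log n)$, since $\bbE N=O(\log n)$. Finally, $\sum_{j<N'}\Delta_j=\log n+O(\log R)$. Thus the left-hand side of \eqref{eq:lln} is at most $C(\eps+M^{-c/2})\log n+o(\log n)$. Letting $\eps\to0$ and $M\to\infty$ proves \eqref{eq:lln}.

\medskip\noindent\textbf{(ii)} The variance is the expected number of loops surrounding exactly one of $u$ and $v$. Reveal the outermost loop that surrounds $u$ but not $v$, and let $d$ be its distance to $u$. Set $d=1$ if there is no such loop. Then $d\le|u-v|$, and by Lemma~\ref{lem:loops}(i) the variable $\log(|u-v|/d)$ has bounded expectation.

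By (i), applied inside this loop, the expected number of loops surrounding $u$ but not $v$ is $(\pi^{-2}+o(1))\log|u-v|$. The same holds with $u$ and $v$ exchanged.
\end{proof}

\end{document}
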